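# Bounded short presentations of the Ree groups ²G₂(q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q\ge 3^9$ we show that the Ree group ${}^2G_2(q)$ is obtained from the amalgam of a Borel subgroup and a torus normaliser by adding two relations, and that two is the minimum. We deduce a presentation with 10 generators, 95 relations and word length $O(\log q)$. This removes the only exception from the theorem of Guralnick, Kantor, Kassabov and Lubotzky on bounded short presentations of finite simple groups. It also completes the proofs of the Short Presentation Conjecture and of Mann's conjecture.

## 1. Introduction

The *length* of a presentation is the number of generators plus the total word length of the relators.

### Previous results

Babai and Szemerédi [BSz] conjectured in 1984 that every finite simple group $G$ has a presentation of length polynomial in $\log|G|$. Mann [M] conjectured that $O(\log |G|)$ relations always suffice.

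Babai, Goodman, Kantor, Luks and Pálfy [BGKLP] obtained length $O(\log^2|G|)$ outside the families $\mathrm{PSU}_3(q)$, $\mathrm{Sz}(q)$ and ${}^2G_2(q)$. The first of these families was settled by Hulpke and Seress [HS], and the second follows from Suzuki's work [Su]. The strongest general result is due to Guralnick, Kantor, Kassabov and Lubotzky.

> **[GKKL1, Theorem A].** There is a constant $C_0$ such that every nonabelian finite simple group of rank $r$ over $\mathbb F_q$, *with the possible exception of the Ree groups ${}^2G_2(q)$*, has a presentation with at most $C_0$ generators and relations and length at most $C_0(\log r+\log q)$.

Here $A_n$ has rank $n-1$ and $q=1$. The same exception appears in [GKKL2]. For the Ree groups, [GKKL1] gives bounded *profinite* presentations and records that neither a short nor a bounded presentation is known. Steinberg's presentation [St] has about $q^2$ relations even after conjugate relations are discarded.

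Hulpke, Kassabov, Seress and Wilson have announced a short presentation of the Ree groups in talks since 2020. According to [GKL], it had not appeared by August 2026. I have not seen their presentation or its bounds, and the work below is independent of it.

### New results

Let $G={}^2G_2(q)$. Let $B=U\rtimes H$ be a Borel subgroup and $w$ an involution inverting $H$, in the coordinates of Section 2. Put
$$\Delta=\langle B,w\mid w^2=1,\ h^w=h^{-1}\ (h\in H)\rangle=B*_H\langle H,w\rangle .$$

**Theorem A.** *If $q\ge3^9$, then $G$ is the quotient of $\Delta$ by the two relations*
$$w\,(0,0,1)\,w=(1,1,-1)\,w\,(1,0,-1),\tag{R1}$$
$$w\,(1,0,0)\,w=(1,0,0)\,w\,h(-1)\,(-1,-1,0).\tag{R2}$$
*It is not the quotient of $\Delta$ by any single relation.*

**Theorem B.** *If $q\ge3^9$, then $G$ has a presentation with 10 generators, 95 relations and length $O(\log q)$. Given the minimal polynomial of a generator of $\mathbb F_q^*$, it can be written down in time polynomial in $\log q$.*

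These explicit statements do not cover $q=27,243,2187$. Those three groups affect only the constants in the following corollary, which has no exceptions.

**Corollary C.** *There is an absolute constant $C$ such that the following hold.*

1. *Every nonabelian finite simple group of rank $r$ over $\mathbb F_q$ has a presentation with at most $C$ generators and relations and length at most $C(\log r+\log q)$.*
2. *Every finite simple group has a presentation with 2 generators and at most $C$ relations.*
3. *Every finite simple group $S$ has a presentation of length $O(\log|S|)$, and every finite group $E$ has one of length $O(\log^3|E|)$.*

*Proof.* For (1), combine [GKKL1, Theorem A], Theorem B, and any fixed presentations of the three remaining groups.

For (2), use the classification, the 2-generation of finite simple groups, and [GKKL1, Lemma 2.1]. That lemma converts a presentation of a 2-generated finite group into a 2-generator presentation with two more relations.

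The first part of (3) follows from (1) and the classification, since a cyclic group of order $p$ has a presentation of length $O(\log p)$. The second part follows from [BGKLP, Theorem 1.4], which derives the bound $O(\log^3)$ for all finite groups from the bound $O(\log^2)$ for simple groups. ∎

### Method

The starting point is the covering method for intransitive geometries of Gramlich, Horn, Pasini and Van Maldeghem [GHPV]. They study a $G_2$-geometry with two orbits of point–plane flags, where an element of a line stabiliser fuses the two kinds of plane. The coset geometry of the universal group has the same residues as the original geometry, as one sees by assembling each residue from the two orbits. It is therefore a cover, and the presentation is correct exactly when this cover is trivial.

The Ree group acts similarly on its points, pairs of points and *circles* [T, HSV]. There are two orbits of incident point–circle pairs, and $w$ carries a circle of one kind to a circle of the other. The theorem of [GHPV] does not apply literally, so we build the cover directly in Section 5.

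The main new tool is a finiteness criterion for 2-complexes (Section 3). It bounds the degree of the cover by $O(q^2)$, and a cover that small must be trivial. Section 6 then presents a central extension of $B$ with boundedly many relations.

## 2. The Ree groups

Groups act on the right, $g^h=h^{-1}gh$, and $[g,h]=g^{-1}g^h$. Let $F=\mathbb F_q$, where $q=3^n$ and $n\ge3$ is odd. Put $\theta=3^{(n+1)/2}$, so that $t^{\theta^2}=t^3$ for $t\in F$.

We use Tits' description of $G$ [T], in the form proved by De Medts and Weiss [DW, Theorem 1.1]. The group $U$ is $F^3$ with product
$$(a,b,c)(a',b',c')=(a+a',\ b+b'+aa'^{\theta},\ c+c'+ab'-ba'-aa'^{\theta+1}).$$
We write $1$ for its identity. The group $H=\{h(t):t\in F^*\}\cong F^*$ acts by
$$(a,b,c)^{h(t)}=(ta,\ t^{\theta+1}b,\ t^{\theta+2}c).$$
The group $B=U\rtimes H$ acts on $\Omega=U\cup\{\infty\}$, fixing $\infty$, with $U$ acting by right multiplication. The involution $w$ interchanges $\infty$ and $1$. It sends any other point $(a,b,c)$ to $\omega(a,b,c)=(-f_1/f_3,-f_2/f_3,-c/f_3)$, where
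$$\begin{aligned}
f_1&=a^\theta b^\theta-c^\theta+ab^2+bc-a^{2\theta+3},\\
f_2&=a^2b-ac+b^\theta-a^{\theta+3},\\
f_3&=-ac^\theta+a^{\theta+1}b^\theta-a^{\theta+3}b-a^2b^2+b^{\theta+1}+c^2-a^{2\theta+4}.
\end{aligned}$$
Then $G=\langle B,w\rangle$ is simple and 2-transitive on $\Omega$, with $G_\infty=B$, and $w$ inverts $H$. We use two further published facts.

* **(F1)** Every proper subgroup of $G$ has index at least $q^3+1$ [K].
* **(F2)** The Schur multiplier of $G$ is trivial [AG].

Write $y(b)=(0,b,0)$, $z(c)=(0,0,c)$, $Y=y(F)$, $Z=z(F)$ and $U_2=Y\times Z$. The product formula gives
$$(a,b,c)^{-1}=(-a,\,-b+a^{\theta+1},\,-c),\qquad (0,b,c)^{(a,0,0)}=(0,b,c+ab).\tag{1}$$
It follows that $Z$ is the centre of $U$. Since $t^{(\theta+2)(2-\theta)}=t$, the group $H$ is transitive on $Z^\#=Z\setminus\{1\}$. Since $-1$ is a nonsquare, $H=H^2\times\langle h(-1)\rangle$.

Fix a generator $\zeta$ of $F^*$. The element $h(\zeta^2)$ acts on each of $U/U_2$, $Y$ and $Z$ by a scalar different from $1$. For $Y$, this uses $t^{(\theta+1)(\theta-1)}=t^2$. Hence
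$$U=[U,H^2].\tag{2}$$

**Lemma 2.1.** *Relations* (R1) *and* (R2) *hold in $G$.*

*Proof.* For $1\ne u\in U$, put $u_1=\omega(u^{-1})^{-1}$ and $u_2=\omega(u)$. The element $u_1^{-1}(wuw)u_2^{-1}$ interchanges $\infty$ and $1$, and sends $u_1$ to $u_2^{-1}$. Therefore $wuw=u_1whu_2$, where $h\in H$ satisfies $\omega(u_1)^h=u_2^{-1}$. Substitution gives the following values.

| $u$ | $\omega(u^{-1})$ | $u_1$ | $u_2$ | $\omega(u_1)$ | $u_2^{-1}$ |
|---|---|---|---|---|---|
| $(0,0,1)$ | $(-1,0,1)$ | $(1,1,-1)$ | $(1,0,-1)$ | $(-1,1,1)$ | $(-1,1,1)$ |
| $(1,0,0)$ | $(-1,1,0)$ | $(1,0,0)$ | $(-1,-1,0)$ | $(-1,-1,0)$ | $(1,-1,0)$ |

So $h=1$ in the first row and $h=h(-1)$ in the second. ∎

Write these two relations as $wuw=u_1wh(\varepsilon)u_2$, with $\varepsilon=1$ and $\varepsilon=-1$ respectively. Conjugating by $h=h(t)$ shows that, as a relation on $\Delta$, each is equivalent to
$$h(\varepsilon t^2)=w\,(u_1^{h})^{-1}\,w\,u^{h^{-1}}\,w\,(u_2^{h})^{-1}.\tag{3}$$
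Every element of $H$ occurs as the left side of such a relation.

## 3. A finiteness criterion

**Theorem 3.1.** *Let $0<\lambda<\delta\le1$ and $m>0$. Let $X$ be a connected 2-dimensional simplicial complex, possibly infinite. Suppose that every vertex link is a $D$-regular graph on $N$ vertices with the following properties.*

1. *All adjacency eigenvalues on functions of sum zero have absolute value at most $\lambda D$.*
2. *Any two distinct vertices have at most $R$ common neighbours.*
3. *For each vertex $v$, at least $\delta N$ vertices have at least $m$ common neighbours with $v$.*

*Put*
$$\rho=\frac{\lambda}{1-\lambda},\qquad \kappa=\frac{(\delta-\lambda)^2D^2}{N(D/m+R)}.$$
*If $\kappa>\rho$, then $X$ is finite and has at most $N^2/(m(\kappa-\rho))$ vertices.*

*Proof.* Let $X(v)$ be the set of neighbours of $v$, let $L_v$ be its link, and let $|X|$ be the number of vertices. Define a self-adjoint contraction $M$ on real square-summable functions on the vertices by
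$$Mf(v)=\frac1N\sum_{x\in X(v)}f(x).$$

*Step 1: an upper bound.* This is Garland's local-to-global argument [Ga, O]. Apply hypothesis 1 to the restriction of a finitely supported $f$ to $L_v$. Summing over ordered adjacent pairs gives
$$\sum_{x\sim x'\text{ in }L_v}f(x)f(x')\le D\Big(\lambda\sum_{x\in X(v)}f(x)^2+(1-\lambda)N\,Mf(v)^2\Big).$$
Every edge lies in $D$ triangles. Summing over $v$ and dividing by $DN$, we obtain
$$\langle Mf,f\rangle\le\lambda\|f\|^2+(1-\lambda)\|Mf\|^2.$$
By continuity this holds for all $f$. So every spectral value $\mu$ of $M$ satisfies $(1-\mu)(\lambda-(1-\lambda)\mu)\ge0$, which means that $\mu=1$ or $\mu\le\rho$.

If $1$ is in the spectrum, it is isolated and hence an eigenvalue. Its eigenfunctions are constant, by connectedness and the maximum principle. Thus, for $f$ supported on a finite set $W$,
$$\langle Mf,f\rangle\le\rho\|f\|^2+\frac{(\sum f)^2}{|X|}\le\Big(\rho+\frac{|W|}{|X|}\Big)\|f\|^2,\tag{4}$$
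where $1/|X|=0$ if $X$ is infinite.

*Step 2: a test function.* Fix a vertex $o$, and put
$$a(x)=|X(o)\cap X(x)|,\qquad W=\{x:a(x)\ge m\},\qquad f=\sqrt a\cdot 1_W.$$
Since $\sum_x a(x)=N^2$, we have $|W|\le N^2/m$. For $v\in X(o)$ let $W_v=W\cap X(v)$. Then
$$\|f\|^2=\sum_{x\in W}a(x)=\sum_{v\in X(o)}|W_v|.$$
A common neighbour of $o$ and $x$ in $L_v$ belongs to $X(o)\cap X(x)$. Hypothesis 3 therefore gives $|W_v|\ge\delta N$. In particular $f\ne0$.

For $x,x'\in W$, let $\nu(x,x')$ be the number of $v\in X(o)$ such that $\{v,x,x'\}$ is a triangle of $X$. This function is symmetric and vanishes unless $x,x'$ are adjacent. Applying hypothesis 1 to the indicator function of $W_v$ gives
$$\sum_{x,x'\in W}\nu(x,x')\ge\sum_{v\in X(o)}D\Big(\frac{|W_v|^2}{N}-\lambda|W_v|\Big)\ge(\delta-\lambda)D\|f\|^2.\tag{5}$$

Now fix $x\in W$. The sum $\sum_{x'}\nu(x,x')^2$ counts triples $(v,v',x')$ such that $v,v'\in X(o)\cap X(x)$ and $x'\in W$ is a common neighbour of $v$ and $v'$ in $L_x$. By hypothesis 2,
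$$\sum_{x'}\nu(x,x')^2\le a(x)D+a(x)^2R\le a(x)^2(D/m+R).$$
We have $1/(f(x)f(x'))\le\frac12(1/a(x)+1/a(x'))$. By the symmetry of $\nu$, it follows that
$$\sum_{x,x'\in W}\frac{\nu(x,x')^2}{f(x)f(x')}\le\sum_{x\in W}\frac1{a(x)}\sum_{x'}\nu(x,x')^2\le(D/m+R)\|f\|^2.\tag{6}$$

The sum of $f(x)f(x')$ over ordered adjacent pairs is $N\langle Mf,f\rangle$. So (5), (6) and the Cauchy–Schwarz inequality give
$$(\delta-\lambda)^2D^2\|f\|^4\le N\langle Mf,f\rangle\,(D/m+R)\|f\|^2.$$
That is, $\langle Mf,f\rangle\ge\kappa\|f\|^2$. By (4), $|W|/|X|\ge\kappa-\rho>0$, and the theorem follows. ∎

## 4. The link graph

Put $\gamma(t)=(t,0,-t^{\theta+2})$ for $t\in F$. Thus $\gamma(0)=1$, and $\gamma(t)=(1,0,-1)^{h(t)}$ for $t\ne0$. By (1),
$$\sigma(a,t):=\gamma(t+a)\gamma(t)^{-1}=(a,\ -at^\theta,\ \varphi(a,t)),$$
where
$$\varphi(a,t)=t^{\theta+2}-(t+a)^{\theta+2}=at^{\theta+1}-a^\theta t^2-a^2t^\theta+a^{\theta+1}t-a^{\theta+2}.\tag{7}$$

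Let $S=\{\sigma(a,t):a\ne0,\ t\in F\}$. This set is closed under inversion and under $H$. The first two coordinates of $\sigma(a,t)$ show that

$(*)$ $S$ contains exactly one element of each coset of $Z$ outside $U_2$, and no element of $U_2$.

Let $L$ be the graph on $U$ in which $u\sim v$ if $uv^{-1}\in S\cup Z^\#$. It has $N=q^3$ vertices and degree $D=q^2-1$. The group $B$ acts on it vertex-transitively. Let $A_L$ be its adjacency operator.

**Lemma 4.1.** *Every eigenvalue $\mu$ of $A_L$ on functions of sum zero satisfies $\mu^2\le D^2/(q-2)$.*

*Proof.* First consider functions that are constant on cosets of $Z$. By $(*)$, $A_L$ acts on them as $(q-1)I$ plus the adjacency operator of the complete $q$-partite graph with parts of size $q$. The nontrivial eigenvalues here are $q-1$ and $-1$, which satisfy the bound.

On the orthogonal complement we use a multiplicity argument, as in [SX]. Each eigenspace there is a complex $B$-module with no nonzero $Z$-fixed vector. It therefore contains a character of $U_2$ that is nontrivial on $Z$. These characters are
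$$(0,b,c)\mapsto \exp\big(2\pi i\operatorname{Tr}(\beta b+\eta c)/3\big),\qquad \beta\in F,\ \eta\in F^*.$$
The group $B$ permutes them transitively: $H$ is transitive on the values of $\eta$, and by (1) the group $U$ shifts $\beta$ by arbitrary multiples of $\eta$. So the eigenspace has dimension at least $q^2-q$. Hence $(q^2-q)\mu^2\le\operatorname{tr}A_L^2=ND$, and
$$\frac{\mu^2}{D^2}\le\frac{q^2}{(q-1)(q^2-1)}\le\frac1{q-2}.\qquad∎$$

**Lemma 4.2.** *Two distinct vertices of $L$ have at most $6q$ common neighbours.*

*Proof.* Fix $g=(\alpha,\beta,\eta)\ne1$. We count the factorisations $g=ss'$ with $s,s'\in S\cup Z^\#$.

*Case $\alpha\ne0$.* By $(*)$, at most two factorisations have a factor in $Z^\#$. The others have the form $g=\sigma(a,t)\sigma(a',t')$ with $a'=\alpha-a$. Fix one of the $q-2$ possible values of $a$.

The second coordinate gives $-at^\theta-a't'^\theta+aa'^\theta=\beta$. Hence $t'=kt+l$ for constants $k,l$, with $k^\theta=-a/a'$. Here $k\ne0$, and $k\ne1$ because $\alpha\ne0$. The third coordinate gives
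$$\varphi(a,t)+\varphi(a',t')-aa't'^\theta+aa't^\theta-aa'^{\theta+1}=\eta.$$
Substitute $t'=kt+l$ and use (7). The result is a linear relation between $t^{\theta+1},t^2,t^\theta,t$ and $1$. Since $a=-a'k^\theta$ and $a^\theta=-a'^\theta k^3$, the coefficients of $t^{\theta+1}$ and $t^2$ are
$$a+a'k^{\theta+1}=a(1-k),\qquad -a^\theta-a'^\theta k^2=-a'^\theta k^2(1-k).$$
Both are nonzero. So the relation has the form
$$P(t)\,t^\theta=Q(t),\qquad P=p_1t+p_0,\quad Q=r_2t^2+r_1t+r_0,\quad p_1r_2\ne0.$$
Apply $\theta$, multiply by $P(t)^2$, and replace $P(t)t^\theta$ by $Q(t)$. This gives
$$t^3P\,(p_1^\theta Q+p_0^\theta P)=r_2^\theta Q^2+r_1^\theta QP+r_0^\theta P^2.$$
The left side has degree exactly 6 in $t$, and the right side has degree 4. There are thus at most six values of $t$. The total is at most $6(q-2)+2$.

*Case $\alpha=0$.* Either both factors lie in $Z^\#$, which gives at most $q-1$ factorisations, or both lie in $S$. In the latter case write $s=\sigma(a,t)$ and $s'^{-1}=\sigma(a,t+l)$. The equation $s=gs'^{-1}$ becomes
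$$l^\theta=\beta/a,\qquad \varphi(a,t+l)-\varphi(a,t)=\beta a-\eta.$$
We have $l\neq0$, since $g\ne1$. Fix $a$, and hence $l$. By (7), the second equation is a linear relation between $t^\theta,t$ and $1$, in which $t^\theta$ has coefficient $al\ne0$.

Write it as $t^\theta=et+e'$. Then $t^3=e^\theta(et+e')+e'^\theta$, which has at most three solutions. The total is at most $4(q-1)$. ∎

**Lemma 4.3.** *Let $q\ge3^9$ and $m=D^2/(6N)$. For each vertex $v$ of $L$, at least $N/3$ vertices have at least $m$ common neighbours with $v$.*

*Proof.* Let $r(x)$ be the number of common neighbours of $v$ and $x$. Then $\sum_x r(x)=D^2$, so the vertices with $r(x)\ge m$ contribute at least $5D^2/6$ to this sum. By vertex-transitivity and Lemma 4.1,
$$\sum_xr(x)^2=\frac{\operatorname{tr}A_L^4}{N}\le\frac1N\Big(D^4+\frac{D^2}{q-2}\,ND\Big)\le\frac{2.01\,D^4}{N}.$$
By Cauchy–Schwarz, the number of these vertices is at least $\frac{25}{36}\cdot\frac{N}{2.01}>\frac N3$. ∎

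**Proposition 4.4.** *Let $q\ge3^9$. A connected 2-dimensional simplicial complex whose vertex links are all isomorphic to $L$ has fewer than $4900\,q^5$ vertices.*

*Proof.* Since $q-2\ge140^2$, hypotheses 1–3 of Theorem 3.1 hold with
$$\lambda=\tfrac1{140},\qquad \delta=\tfrac13,\qquad R=6q,\qquad m=\frac{D^2}{6N}.$$
We have $D^2/N\ge0.99q$ and $D/m\le6.01q$. Therefore
$$\rho=\frac1{139},\qquad \kappa\ge\Big(\frac{137}{420}\Big)^2\frac{0.99}{12.01}>\frac1{115},\qquad\kappa-\rho>\frac1{700}.$$
Finally, $N^2/m<7q^5$. ∎

## 5. Proof of Theorem A

Let $\Gamma$ be the quotient of $\Delta$ by (R1) and (R2). By Lemma 2.1 there is a natural surjection $\Gamma\to G$. Call its kernel $K$. The composite $B\to\Gamma\to G$ is injective, so we regard $B$ as a subgroup of $\Gamma$.

**Step 1: the cover.** Form the graph whose vertices are the cosets $Bg$ with $g\in\Gamma$, where $Bg\sim Bg'$ if $g'g^{-1}\in BwB$. It is connected, and $\Gamma$ acts on it vertex-transitively.

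The neighbours of the vertex $o=B$ are the cosets $Bwu$ with $u\in U$. They are distinct, because the map $Bg\mapsto\infty g$ sends $Bwu$ to $u$. Thus the graph covers the complete graph on $\Omega$, with fibres of size $|K|$.

Conjugating (R1) by $h(t)$ shows that $z_t=z(t^{-\theta-2})$ satisfies
$$Bwz_tw=Bw\gamma(t)\qquad(t\in F^*).\tag{8}$$
The elements $z_t$ exhaust $Z^\#$, so $wZ^\#w\subseteq BwB$. Consequently
$$\mathcal C=\{o\}\cup\{Bwz:z\in Z\}$$
is a clique. Call its $\Gamma$-translates *circles*. Let $X$ be the 2-complex obtained from the graph by adding all 3-subsets of circles as triangles.

**Step 2: the links.** The group $ZH$ stabilises $\mathcal C$ and has two orbits on it, represented by $o$ and $Bw$. Hence the circles through $o$ are the sets $\mathcal Cb$ and $\mathcal Cwb$ with $b\in B$. By (8), these form the two families
$$\{o\}\cup\{Bwzu:z\in Z\},\qquad \{o\}\cup\{Bw\gamma(t)u:t\in F\}\qquad(u\in U).$$
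In the link of $o$, the first family joins $Bwu$ to $Bwv$ exactly when $uv^{-1}\in Z^\#$. The second joins them exactly when $uv^{-1}\in S$. So every link of $X$ is isomorphic to $L$.

Proposition 4.4 now gives $|K|(q^3+1)<4900q^5$. In particular, $\Gamma$ is finite and
$$|K|<4900\,q^2<q^3.\tag{9}$$

**Step 3: $\Gamma$ is the normal closure of $Z$.** Work modulo this normal closure. Relation (R1) puts $w$ in the image of the 3-group $U$. Since $w^2=1$, it follows that $w=1$. As $w$ inverts $H$, the image of $H^2$ is trivial. By (2), so is the image of $U$. Finally, (R2) gives $h(-1)=1$. The quotient is therefore trivial.

Since $Z\le[B,B]$, this also shows that $\Gamma$ is perfect.

**Step 4: $K=1$.** Choose a subgroup $\Gamma_0\le\Gamma$ that is minimal subject to mapping onto $G$. For $k\in K$, the index of $C_{\Gamma_0}(k)$ in $\Gamma_0$ is at most $|K|$. By (9) and (F1), this centraliser maps onto $G$, so it equals $\Gamma_0$. Thus $\Gamma_0$ centralises $K$.

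Since $\Gamma=K\Gamma_0$, the normal subgroup $C_\Gamma(K)$ has index at most $|K|<|U|$. It therefore meets $U$ in a nontrivial normal subgroup, and so meets the centre $Z$ nontrivially. As $H$ is transitive on $Z^\#$, it contains $Z$. By Step 3, $C_\Gamma(K)=\Gamma$.

Hence $\Gamma$ is a perfect central extension of $G$, and $K=1$ by (F2).

**Minimality.** Killing $U$ and $H^2$ maps $\Delta$ onto $(\mathbb Z/2)^2$. A quotient of $\Delta$ by one relation therefore maps onto $\mathbb Z/2$, and cannot be $G$. ∎

## 6. Proof of Theorem B

Following [GKKL1], we replace $H$ by a free abelian group and use Horner's rule to keep words short. The difficulty is to force all the commutation relations of $U$, a group of class 3, with boundedly many relations.

### 6.1 A commutation lemma

The next lemma is a variant of Baumslag's trick [Ba], proved by a norm induction in the style of Bieri and Strebel [BSt].

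**Lemma 6.1.** *Let $a_0=1,a_1,a_2,a_3$ be commuting elements of a group, and let $P,Q$ be subgroups. Suppose that*

* *any two of $P^{a_0},\dots,P^{a_3}$ generate the same subgroup $P^*$;*
* *any three of $Q^{a_0},\dots,Q^{a_3}$ generate the same subgroup $Q^*$;*
* *$[P^*,Q^*]=1$.*

*Then $[P^a,Q^b]=1$ for all $a,b\in\langle a_1,a_2,a_3\rangle$.*

*Proof.* Let $e_0,\dots,e_3$ be the standard basis of $\mathbb Z^4$. For $u\in\mathbb Z^4$ with coordinate sum zero, put $a^u=\prod a_i^{u_i}$. Call $u$ *good* if $[P,Q^{a^u}]=1$. It suffices to show that every $u$ is good.

The vectors $0$ and $e_i-e_j$ are good by the third hypothesis. For fixed $i$, the first two hypotheses give two rules.

* (a) If $u+e_i-e_j$ is good for two values of $j$, then $u$ is good. Indeed, $Q^{a^ua_i}$ commutes with two of the groups $P^{a_j}$, and hence with $P^{a_i}$.
* (b) If $u-e_i+e_j$ is good for three values of $j$, then $u$ is good. Indeed, the three corresponding conjugates of $Q$ generate a group containing $Q^{a^u}$.

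Induct on $\sum u_i^2$. The rules are symmetric in the indices, so assume $u_0\ge u_1\ge u_2\ge u_3$.

If $u_1\ge u_3+2$, apply (a) with $i=3$ and $j=0,1$. If $u_0\ge u_1+2$, apply (b) with $i=0$ and $j=1,2,3$. In both cases the vectors used have smaller norm than $u$.

Otherwise $u_0\in\{u_1,u_1+1\}$ and $u_2,u_3\in\{u_1-1,u_1\}$. Since the coordinate sum is zero, $u=0$ or $u=e_0-e_3$. ∎

### 6.2 The presentation

Put $\tau_0=1$, $\tau_1=\zeta$, $\tau_2=\zeta+1$ and $\tau_3=\zeta-1$. Any two of these form a basis of $V=\mathbb F_3+\mathbb F_3\zeta$. Expanding in characteristic 3 gives
$$\tau_0^{\theta+1}+\tau_1^{\theta+1}+\tau_2^{\theta+1}+\tau_3^{\theta+1}=0.\tag{10}$$

The ten generators and their *values* in $G$ are
$$\mathbf x\mapsto(1,0,0),\qquad \mathbf y\mapsto y(1),\qquad \mathbf z\mapsto z(1),\qquad \mathbf w\mapsto w,$$
$$\mathbf h_i\mapsto h(\tau_i),\qquad \mathbf k_i\mapsto h(\tau_i^{(\theta-1)/2})\qquad(i=1,2,3).$$
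Put $\mathbf h_0=\mathbf k_0=1$ and $\mathbf l_i=\mathbf h_i\mathbf k_i^{-2}$. From $t^{\theta^2}=t^3$ we obtain the following scalar actions of the values.

* $\mathbf h_i$ acts on $U/U_2$, $Y$, $Z$ by $\tau_i$, $\tau_i^{\theta+1}$, $\tau_i^{\theta+2}$ respectively.
* $\mathbf k_i^2$ acts on $Y$, $Z$ by $\tau_i^2$, $\tau_i^{\theta+1}$ respectively. Hence $\mathbf k_i$ acts on $Y$ by $\pm\tau_i$.
* $\mathbf l_i$ acts on $Z$ by $\tau_i$.

We call the triples
$$(v;\,g_i;\,g_i')=(\mathbf x;\mathbf h_i;\mathbf k_i),\qquad(\mathbf y;\mathbf k_i;\mathbf h_i),\qquad(\mathbf z;\mathbf l_i;\mathbf k_i)$$
the three *layers*. They correspond to $U/U_2$, $Y$ and $Z$. In each layer $g_i$ acts by $\pm\tau_i$. Let $\mu$ denote the minimal polynomial over $\mathbb F_3$ of the scalar $\pm\zeta$ by which $g_1$ acts. It has degree $n$.

For a polynomial $f$ with coefficients $c_0,\dots,c_d\in\{0,\pm1\}$, define
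$$v^{f(g)}=v^{c_0}g^{-1}v^{c_1}g^{-1}\cdots g^{-1}v^{c_d}g^d=\prod_{j=0}^d(v^{c_j})^{g^j}.$$
Each $u\in U$ is the value of a unique *standard word*
$$\mathrm{sw}(u)=\mathbf x^{f(\mathbf h_1)}\,\mathbf y^{f'(\mathbf k_1)}\,\mathbf z^{f''(\mathbf l_1)},$$
where $f,f',f''$ are polynomials of degree less than $n$. This word has length $O(n)$. If a word $W$ has value $u\in U$, let $\mathrm{Rel}(W)$ be the relation $W=\mathrm{sw}(u)$.

Let $\widehat G$ be the group on the ten generators with the following relations.

| | Relations | Number |
|---|---|---|
| P1 | The six generators $\mathbf h_i,\mathbf k_i$ commute. | 15 |
| P2 | For each layer, $\mathrm{Rel}(W)$ for $W=v^3,\ [v,v^{g_1}],\ v^{\mu(g_1)},\ v^{g_2},\ v^{g_3},\ v^{g_1'},\ v^{g_2'},\ v^{g_3'}$. | 24 |
| P3 | $[\mathrm{sw}(y(\zeta^i)),\mathbf z^{\mathbf k_j^2}]=1$ for $0\le i\le3$, $0\le j\le2$. | 12 |
| P4 | $[\mathbf x^{\mathbf h_e},\mathrm{sw}(z(\zeta^{i+j\theta}))]=1$ for $0\le e\le1$, $0\le i\le3$, $0\le j\le2$. | 24 |
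| P5 | $\mathrm{Rel}([\mathbf x^{\mathbf h_e},\mathbf y^{\mathbf h_j}])$ for $0\le e\le1$, $0\le j\le2$. | 6 |
| P6 | $\mathbf w^2=1$, and $\mathbf w$ inverts each of the six generators $\mathbf h_i,\mathbf k_i$. | 7 |
| P7 | Relation (R1), written with standard words. | 1 |
| P8 | For each of the six generators $\mathbf h_i,\mathbf k_i$, a relation (3) with that generator on the left, written with standard words. | 6 |

There are 95 relations, each of length $O(n)$. Writing them down requires only field arithmetic, linear algebra over $\mathbb F_3$, and square roots. Square roots are computed by exponentiation, since $q\equiv3\pmod4$. So the construction takes time polynomial in $n$.

All the relations hold in $G$. Evaluation is therefore a surjection $\pi:\widehat G\to G$, and it remains to prove that $\pi$ is injective.

### 6.3 The unipotent subgroup

Inside $\widehat G$, let $T$ be the abelian group generated by the $\mathbf h_i$ and $\mathbf k_i$. Put
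$$E=\langle\mathbf x,\mathbf y,\mathbf z,T\rangle,\quad \widetilde Y=\langle\mathbf y^T\rangle,\quad\widetilde Z=\langle\mathbf z^T\rangle,\quad\widetilde U=\langle\mathbf x^T,\mathbf y^T,\mathbf z^T\rangle.$$
All spans below are over $\mathbb F_3$.

**Step 1: $\pi$ maps $\widetilde Y$ and $\widetilde Z$ isomorphically onto $Y$ and $Z$.** Let $v$ be $\mathbf y$ or $\mathbf z$. The right sides of its relations P2 involve only $v$ and $g_1$.

These relations make $\langle v,v^{g_1}\rangle$ a quotient of the additive group $V$, with $v^{g_i}$ the image of $\pm\tau_i$. So any two of $v^{g_0},\dots,v^{g_3}$ generate this abelian group. Lemma 6.1, with $P=Q=\langle v\rangle$, shows that
$$J=\langle v^{g_1^j}:j\in\mathbb Z\rangle$$
is abelian. It has exponent dividing 3 and is a cyclic $\mathbb F_3[g_1^{\pm1}]$-module annihilated by $\mu(g_1)$. Hence $|J|\le q$.

Each $g\in\{g_i,g_i'\}$ commutes with $g_1$ and satisfies $v^g\in J$. So $g$ normalises the finite group $J$. These elements generate $T$, so $J=\langle v^T\rangle$. Its image under $\pi$ has order $q$, which proves the claim.

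We now use the coordinates $y(b)$ and $z(c)$ in $\widetilde Y$ and $\widetilde Z$. The group $T$ acts on them through its values in $H$.

**Step 2: $[\widetilde Y,\widetilde Z]=1$.** Apply Lemma 6.1 with $a_i=\mathbf k_i^2$, $P=y(V)$ and $Q=\langle\mathbf z\rangle$.

If $s,t$ are two of the $\tau_i$, then
$$s^2V+t^2V=\operatorname{span}(s^3,s^2t,st^2,t^3)=\operatorname{span}(1,\zeta,\zeta^2,\zeta^3).$$
This gives the hypothesis on $P$. The hypothesis on $Q$ follows from (10), and P3 says that $[P^*,Q^*]=1$.

Thus $\mathbf z$ commutes with every $y(\zeta^{2j})$. These elements generate $\widetilde Y$, because every element of $F$ is plus or minus a square. Conjugating by $T$ proves the claim. Hence $\widetilde U_2=\widetilde Y\widetilde Z$ is an abelian group normalised by $T$.

**Step 3: $\mathbf x$ centralises $\widetilde Z$.** Apply Lemma 6.1 with
$$a_i=\mathbf h_i,\qquad P=\langle\mathbf x,\widetilde U_2\rangle,\qquad Q=z(I),\qquad I=\operatorname{span}(1,\zeta,\zeta^\theta,\zeta^{\theta+1}).$$

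By P2,
$$\mathbf x^3\in\widetilde U_2,\qquad \mathbf x^{\mathbf h_2}\in\mathbf x\,\mathbf x^{\mathbf h_1}\widetilde U_2,\qquad \mathbf x^{\mathbf h_3}\in\mathbf x^{-1}\mathbf x^{\mathbf h_1}\widetilde U_2.$$
So any two of the $P^{\mathbf h_i}$ generate $P^*=\langle\mathbf x,\mathbf x^{\mathbf h_1},\widetilde U_2\rangle$. For the pair $i=2,3$, note that the group generated contains both $\mathbf x^2$ and $\mathbf x^3$.

Any three of the $\tau_i$ are, up to signs, $s,t,s+t$ for some basis $s,t$ of $V$. Write $\bar s=s^\theta$ and $\bar t=t^\theta$, so that $I=\operatorname{span}(s\bar s,t\bar s,t\bar t,s\bar t)$. We claim that
$$s^2\bar s\,I+t^2\bar t\,I+(s+t)^2(\bar s+\bar t)\,I\tag{11}$$
is the span of the twelve monomials $s^it^{3-i}\bar s^{\,j}\bar t^{\,2-j}$, where $0\le i\le3$ and $0\le j\le2$.

It is contained in that span. The first two summands supply all the monomials except
$$st^2\bar s^2,\qquad t^3\bar s^2,\qquad s^2t\bar t^2,\qquad s^3\bar t^2.$$
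Multiply $(s+t)^2(\bar s+\bar t)=(s^2-st+t^2)(\bar s+\bar t)$ by $s\bar s$, $t\bar s$, $t\bar t$ and $s\bar t$. Modulo the first two summands, the products are
$$st^2\bar s^2,\qquad (t^3-st^2)\bar s^2,\qquad s^2t\bar t^2,\qquad(s^3-s^2t)\bar t^2.$$
This proves the claim.

The space (11) is therefore $\operatorname{span}\{\zeta^{i+j\theta}:0\le i\le3,\ 0\le j\le2\}$, whichever three $\tau_i$ were chosen. This gives the hypothesis on $Q$. Step 2 and P4 give $[P^*,Q^*]=1$.

Hence $\mathbf x$ commutes with every $z(\zeta^{j(\theta+2)})$, and so with $\widetilde Z$. In particular, $\widetilde Z$ is normal in $E$.

**Step 4: $\widetilde U_2$ is normal in $E$.** Work in $E/\widetilde Z$. Apply Lemma 6.1 with $a_i=\mathbf h_i$, with $P$ as in Step 3, and with $Q=\langle\mathbf y\rangle$.

The hypothesis on $Q$ follows from (10). The commutators in P5 have values in $Z$, so $[P^*,Q^*]=1$ in this quotient. Thus $\mathbf x$ commutes modulo $\widetilde Z$ with every $y(\zeta^{j(\theta+1)})$.

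The powers of $\zeta^{\theta+1}$ include all nonzero squares, since $\zeta^{(\theta+1)(\theta-1)}=\zeta^2$. So $\mathbf x$ centralises $\widetilde U_2/\widetilde Z$, and the claim follows.

**Step 5: $\pi$ maps $\widetilde U$ isomorphically onto $U$.** In $E/\widetilde U_2$, the right sides of the relations P2 for $\mathbf x$ involve only $\mathbf x$ and $\mathbf h_1$. The argument of Step 1 now gives $|\widetilde U/\widetilde U_2|\le q$. So $|\widetilde U|\le q^3$, while $\pi(\widetilde U)=U$.

### 6.4 Conclusion

Let $T_0=T\cap\ker\pi$. It centralises $\widetilde U$, because $[\widetilde U,T_0]\le\widetilde U\cap\ker\pi=1$. It is also centralised by $T$ and inverted by $\mathbf w$. So $T_0$ is normal in $\widehat G$.

Since $\zeta$ generates $F^*$, we have $\pi(T)=H$. Together with Step 5, this shows that $\pi$ induces an isomorphism $E/T_0\cong B$.

By P6, the group $\widehat G/T_0$ is a quotient of $\Delta$. It satisfies (R1) by P7. Since $\zeta$ is a nonsquare, the relation P8 for $\mathbf h_1$ is a relation (3) with $\varepsilon=-1$, which is equivalent to (R2). Theorem A therefore gives $\ker\pi=T_0$.

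Modulo the normal closure of $\widetilde U$, relation P7 gives $\mathbf w=1$, and then P8 gives $T=1$. So $\widehat G$ is the normal closure of $\widetilde U$. This has two consequences.

* The normal subgroup $C_{\widehat G}(T_0)$ contains $\widetilde U$, so $T_0$ is central.
* By (2), $\widetilde U=[\widetilde U,T]$, so $\widehat G$ is perfect.

By (F2), $T_0=1$. Hence $\widehat G\cong G$. ∎
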